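# Limit laws for the empirical Monge cost in dimension two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit law of $\sqrt n\,(W_1(P_n,Q)-\mathbb EW_1(P_n,Q))$ in every dimension $d\ge2$, for a broad class of absolutely continuous $P$, without assuming that the Kantorovich potential is unique. This answers Problem 1 of del Barrio, González-Sanz, Loubes and Rodríguez-Vítores. We also treat two samples and find the limit of the rescaled bias. The proof applies the directional derivative of the supremum at the scale of the bias. At that scale the sampling noise acts as a deterministic concave energy, which selects among the potentials.

## 1. Introduction

Let $P,Q$ be probability measures on $\mathbb R^d$, let $P_n$ be the empirical measure of $n$ independent draws from $P$, and let $W_1$ be the transport cost for $|x-y|$. If $P$ has finite variance, then
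$$\sqrt n\,\big(W_1(P_n,Q)-\mathbb EW_1(P_n,Q)\big)\tag{1}$$
is bounded in $L^2$. Problem 1 of [BGLR] asks for conditions under which (1) has a limit law when $d>1$.

Write $\mu f=\int f\,d\mu$. Let $\mathcal L$ be the set of 1-Lipschitz functions vanishing at $0$. It is a compact metrizable space under locally uniform convergence. By duality,
$$W:=W_1(P,Q)=\max_{\mathcal L}F,\qquad F(f)=(P-Q)f.$$
The maximizers form the compact convex set $S$ of *Kantorovich potentials*.

Our starting point is the directional differentiability of the supremum, developed by Cárcamo, Cuevas and Rodríguez [CCR, Theorem 2.1, Corollary 2.3] following Shapiro [S]. For continuous functions $F,G$ on a compact metric space $K$,
$$\lim_{t\downarrow0}\frac{\max_K(F+tG)-\max_KF}{t}=\max_{\operatorname{argmax}_KF}G.\tag{2}$$
In [CCR] this gives limit laws for suprema over Donsker classes. When $P$ has a density and $d\ge2$, the class $\mathcal L$ is not Donsker.

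### Previous results

* The limit of (1) is known for $d=1$ [BGM, BGLR]. Formula (2) also gives limit laws for transport costs in Donsker regimes, such as the discrete and semidiscrete ones [HKMS].
* For strictly convex costs, Gaussian fluctuations are known in all dimensions [BL, BGL]. The argument needs a unique potential. For $W_1$, uniqueness fails whenever $P$ charges the complement of the closed convex hull of $\operatorname{supp}(P-Q)$. The recent fluctuation results [FM] concern the quadratic cost on the torus.
* For $P=Q$, the asymptotics of the mean are known for $d\ge3$ [DY, BB]. For the uniform law in the plane, the order is due to [AKT]. The constant was recently obtained on the torus [AGGT] and on the square [HWWM].
* For $P\ne Q$ in the plane, Xu [X] determined the bias of the quadratic cost and noted that the unsquared distance requires new ideas.

### New results

Let $d\ge2$. Let $Q_m$ be the empirical measure of an independent sample from $Q$, with $n/m\to\lambda\in[0,\infty)$. The one-sample case is included as $m=\infty$, $Q_m=Q$, $\lambda=0$. Let $B$ be the closed unit ball, and put
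$$W_n=W_1(P_n,Q_m),\qquad \alpha=1-\tfrac1d,\qquad t_n=\begin{cases}n^{-1/d},&d\ge3,\\ \sqrt{\log n/n},&d=2.\end{cases}$$
Let $q$ be the density of the absolutely continuous part of $Q$. We assume the following.

**(A)** $P$ has a density $p$, and $Q$ has a finite mean. Each sampled measure has a finite second moment (a finite moment of some order $>2$ if $d=2$).

**(B)** Only if $d=2$: for $P$-a.e. $x$ with $p(x)=q(x)$, we have $|P-Q|(x+rB)=O(r^k)$ as $r\to0$, for every $k$.

Condition (B) holds if $P-Q$ has a $C^\infty$ density near $P$-a.e. point, because almost every zero of a smooth function has infinite order.

**Theorem 1 (bias and selection).** There is a continuous, radial, strictly concave function $H_\lambda:B\to[0,\infty)$, vanishing on $\partial B$ and depending only on $d$ and $\lambda$, with the following property. Under (A) and (B), the functional
$$\mathcal H(f)=\int H_\lambda(\nabla f)\,p^\alpha\,dx$$
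attains its maximum over $S$ on a nonempty compact convex set $S^*$, and
$$\frac{W_n-W}{t_n}\longrightarrow\max_S\mathcal H\quad\text{in }L^1 .$$
Any empirical potentials $f_n\in\mathcal L$ satisfy $\operatorname{dist}(f_n,S^*)\to0$ in probability.

For $d=2$ we have $H_\lambda=\sqrt{1+\lambda}\,H_*$, where $H_*$ is the radial concave solution, constructed in Section 5, of
$$4\pi H_*\sqrt{\det D^2H_*}=1\ \text{ in }\operatorname{int}B,\qquad H_*=0\ \text{ on }\partial B.\tag{3}$$

In particular, the bias has exact order $t_n$ if and only if some potential has $|\nabla f|<1$ on a set of positive $P$-measure.

Let $\mathbb G$ be the centred Gaussian process, linear in $f$, with variance $\operatorname{Var}_Pf+\lambda\operatorname{Var}_Qf$. Here and below, terms with a factor $\lambda$ are omitted when $\lambda=0$.

**Theorem 2 (limit law).** Assume (A) and (B). Suppose that $p>0$ a.e. on an open set $\Omega$ with $P(\overline\Omega)=1$.

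1. If $\Omega$ is connected, then $f^*\in S^*$ is unique up to a constant on $\operatorname{supp}P\cup\operatorname{supp}Q$, and
$$\sqrt n\,(W_n-\mathbb EW_n)\Rightarrow N(0,\sigma^2),\qquad\sigma^2=\operatorname{Var}_Pf^*+\lambda\operatorname{Var}_Qf^*.$$
Moreover, $\sigma^2>0$ if and only if $P\ne Q$.
2. If $\Omega$ has finitely many components and $P,Q$ have compact support, then
$$\sqrt n\,(W_n-\mathbb EW_n)\Rightarrow\max_{S^*}\mathbb G-\mathbb E\max_{S^*}\mathbb G .$$

In both cases the variances converge as well.

The second limit can be non-Gaussian. If $P=Q$ is uniform on two disjoint closed balls, it is a centred half-normal law.

Absolute continuity cannot simply be dropped.

**Theorem 3.** For every $d\ge2$ there are $P,Q$, both with support equal to the same closed ball, for which (1) does not converge in law.

For $P=Q$ and connected $\Omega$, Theorem 2 gives $\operatorname{Var}W_n=o(1/n)$. For example, the optimal matching length in the planar problem of [AKT] has variance $o(n)$. We do not determine the smaller order of the fluctuations in this case.

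**Method.** We show that $(P_n-P)/t_n$ acts in (2) like a deterministic direction. This direction comes from a cell problem, as in stochastic homogenization [DM]. The main point is its strict concavity. Once the potential is selected, we use the Efron–Stein linearization of [BL].

## 2. Preliminaries

Put $\|\mu\|=\sup_{\mathcal L}|\mu f|$. The mean of $g$ over a cube $I$ is $\langle g\rangle_I$. The space $\operatorname{Lip}_0(D)$ consists of the Lipschitz functions vanishing outside the open set $D$. Our random maximization problems have continuous objectives on compact metric spaces, and we always choose measurable maximizers.

Let $\Pi_\nu$ denote a Poisson process of intensity $\nu$, minus $\nu$. A prime on $\Pi$ indicates an independent process. Put $\beta(w)=w^\alpha$ if $d\ge3$, and $\beta(w)=\sqrt{w\log(2+w)}$ if $d=2$. This function is concave, and $\beta(n)\sim nt_n$. Finally, put
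$$\Lambda(\nu)=\sum_{k\ge0}2^k\nu(A_k)^\alpha,\qquad A_0=B,\quad A_k=2^kB\setminus2^{k-1}B.$$
By (A), $\Lambda$ is finite for each sampled measure. By Hölder's inequality, $\int|g|^\alpha\le C\Lambda(|g|\,dx)$.

**Lemma 1.**

(a) If $\nu$ has mass $w$ and is carried by a cube of side $r$, then
$$\mathbb E\sup\{|\Pi_\nu g|:\operatorname{Lip}g\le1,\ |g|\le r\}\le Cr\beta(w).$$

(b) If $\Lambda(\nu)<\infty$, then $\limsup_n\mathbb E\|\Pi_{n\nu}\|/(nt_n)\le C\Lambda(\nu)$. If $\nu$ is also singular, the limit is $0$.

*Proof.* We use the known bound $\mathbb EW_1(\rho_k,\rho)\le C\beta(k)/k$ for the empirical measure $\rho_k$ of any probability $\rho$ on $[0,1]^d$ [BoL]. Condition on the number $N$ of points. The left side of (a) is then at most $Cr\,\mathbb E\beta(N)+r\,\mathbb E|N-w|$. Now use concavity and $\mathbb E|N-w|\le\min(2w,\sqrt w)$.

Summing (a) over the sets $A_k$ gives the first claim of (b). For the second, the first lets us assume that $\nu$ is carried by a compact null set. Such a set meets $N_r=o(r^{-d})$ cubes of a grid of side $r$. The means of $f$ on these cubes contribute $O_r(\sqrt n)=o(nt_n)$. By (a), the upper limit is therefore at most $Cr\sum_I\nu(I)^\alpha\le CrN_r^{1/d}$, which tends to $0$ with $r$. ∎

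Two processes can be coupled so that $\Pi_\nu-\Pi_{\tilde\nu}=\Pi_{(\nu-\tilde\nu)_+}-\Pi_{(\nu-\tilde\nu)_-}$. So Lemma 1 also bounds the effect of changing an intensity.

Define
$$\nu_n=(P_n-P)-(Q_m-Q),\qquad Z_n=\frac{\Pi_{nP}-\lambda\Pi'_{nQ/\lambda}}{nt_n}.$$
Then $W_n=\max_{\mathcal L}(F+\nu_n)$. There is a coupling with
$$\mathbb E\|\nu_n/t_n-Z_n\|\to0.\tag{4}$$

To see this, note that $e_k=\mathbb E\|k(P_k-P)\|$ is nondecreasing by Jensen's inequality. A Poisson variable of mean $k$ is at least $k$ with probability bounded below, so Lemma 1(b) gives $e_k\le C\beta(k)$. Build $\Pi_{nP}$ from the first $N$ observations, where $N$ is Poisson of mean $n$. Then
$$\mathbb E\|\Pi_{nP}-n(P_n-P)\|\le C\beta(\mathbb E|N-n|)+C\sqrt n=o(nt_n).$$
The same argument applies to $Q$ if $\lambda>0$, because $m-n/\lambda=o(n)$. If $\lambda=0$, then $\mathbb E\|Q_m-Q\|=o(t_n)$.

For an open cube $I$ of side $r$, let $I^\theta$ be the concentric cube of side $(1-2\theta)r$.

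**Lemma 2.** Let $f$ be 1-Lipschitz and let $\ell$ be affine with slope $\xi\in B$. If $|f-\ell|\le\theta(1-|\xi|)r$ on $\partial I$, then some 1-Lipschitz function $\tilde f$ equals $f$ outside $I$ and equals $\ell$ on $I^\theta$.

*Proof.* For $x\in I^\theta$ and $y\in\partial I$,
$$|\ell(x)-f(y)|\le|\xi||x-y|+(1-|\xi|)\theta r\le|x-y|.$$
So the prescribed values are 1-Lipschitz, and McShane's extension theorem applies. ∎

## 3. The cell problem

For $a,b\ge0$ let $\mu=\mu^{a,b}=\Pi_{a\,dx}-\lambda\Pi'_{(b/\lambda)dx}$. Then $\operatorname{Var}(\mu g)=(a+\lambda b)\int g^2$. For a bounded open set $D$ and a compact convex set $K\ni0$, put
$$M(D,K)=\max\{\mu\phi:\ \phi\in\operatorname{Lip}_0(D),\ \nabla\phi\in K\text{ a.e.}\}\ge0.$$
Let $D_R=(0,R)^d$. Let $\omega(R)=1$ if $d\ge3$ and $\omega(R)=\sqrt{2\log R}$ if $d=2$, so that $t_n=n^{-1/d}\omega(n^{1/d})$. For $R\ge2$ and $\xi\in B$, define
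$$H_R(\xi)=H_R(\xi;a,b)=\frac{\mathbb EM(D_R,B-\xi)}{R^d\omega(R)},\qquad \overline H=\limsup_{R\to\infty}H_R,\qquad\underline H=\liminf_{R\to\infty}H_R.$$
Scaling and Lemma 1(a) give
$$\overline H(\xi;a,a)=a^\alpha\,\overline H(\xi;1,1),\qquad|\overline H(\xi;a,b)-\overline H(\xi;a',b')|\le C\big(|a-a'|^\alpha+|b-b'|^\alpha\big).\tag{5}$$

**Lemma 3.** For fixed $a,b$, the functions $H_R$ are concave, uniformly bounded and equicontinuous on $B$, and they vanish on $\partial B$. Hence $\underline H$ and $\overline H$ are continuous, and $\underline H-o(1)\le H_R\le\overline H+o(1)$ uniformly.

*Proof.* Concavity follows by taking convex combinations of admissible functions. Given $\epsilon\in(0,1)$, partition $D_R$ into equal cubes $I$ with side in $[\epsilon/2,\epsilon]$. Let $\bar\mu$ be the function equal to $\mu(I)/|I|$ on $I$. For admissible $\phi$,
$$\mu\phi\le C\epsilon|\mu|(D_R)+\|\bar\mu\|_{H^{-1}(D_R)}\|\nabla\phi\|_{L^2}.$$
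Since $\int\nabla\phi=0$, we have $\|\nabla\phi\|_{L^2}^2\le R^d(1-|\xi|^2)$.

The Dirichlet Green function of $D_R$ is at most $C|x-y|^{2-d}$, or $C\log(2R/|x-y|)$ if $d=2$. As the variables $\mu(I)$ are independent and centred, $\mathbb E\|\bar\mu\|_{H^{-1}}^2\le C_\epsilon R^d\omega(R)^2$. Thus
$$0\le H_R(\xi)\le C\epsilon+C_\epsilon\sqrt{1-|\xi|^2}.$$
This gives boundedness and equicontinuity at $\partial B$. Concavity gives equicontinuity in the interior. ∎

The next lemma removes the boundary condition.

**Lemma 4.** Let $G\ge\overline H$ be continuous and concave on $B$. As $R\to\infty$,
$$\mathbb E\sup_{\operatorname{Lip}f\le1}\left(\frac{\mu\big(1_{D_R}(f-\langle f\rangle_{D_R})\big)}{R^d\omega(R)}-G\big(\langle\nabla f\rangle_{D_R}\big)\right)_+\to0.$$

*Proof.* Rescale to $D=D_1$ by setting $Y_Rg=\mu(1_{D_R}Rg(\cdot/R))/(R^d\omega(R))$. We work on the compact set of 1-Lipschitz functions on $\overline D$ with mean zero. By Lemma 1(a), for a cube $I\subset D$ of side $r$,
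$$\limsup_R\mathbb E\sup\{|Y_R(1_Ig)|:\operatorname{Lip}g\le1,\ |g|\le r\}\le Cr^d.\tag{6}$$

Fix $f$ in this set, and a small $\theta$ with $1/\theta\in\mathbb N$. Partition $D$ into cubes $I$ of side $r$. Let $\ell_I$ be the affine function with slope $\xi_I=\langle\nabla f\rangle_I$ and the same mean on $I$ as $f$. Call $I$ *good* if $|f-\ell_I|\le\theta^2r/2$ on $I$. By Rademacher's theorem, we can choose $r$ so that the other cubes have total volume at most $\theta$. Let $V=\{g:\|g-f\|_\infty<\theta^2r/2\}$.

For $g\in V$ and a good cube $I$, put $v=g-\ell_I$. Let $\phi$ be $(1-\theta)v$ truncated at the levels $\pm\theta\operatorname{dist}(\cdot,\partial I)$, so that $\phi\in\operatorname{Lip}_0(I)$. Almost everywhere, $(1-\theta)\xi_I+\nabla\phi$ either equals $(1-\theta)\nabla g$ or lies within $\theta$ of $(1-\theta)\xi_I$. Hence $\nabla\phi\in B-(1-\theta)\xi_I$.

Write $v=\phi+\theta v+((1-\theta)v-\phi)$. The last term is 4-Lipschitz and bounded by $\theta r$. It is supported in a boundary layer made of at most $2d\theta^{1-d}$ cubes of side $\theta r$. By (6), the last two terms contribute at most $C\theta r^d$. On a cube that is not good, $g-\ell_I$ contributes at most $Cr^d$. The terms $Y_R(1_I\ell_I)$ do not depend on $g$ and are centred. By Jensen's inequality,
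$$\limsup_R\mathbb E\sup_VY_R\le\sum_Ir^dG((1-\theta)\xi_I)+C\theta\le G\big((1-\theta)\langle\nabla f\rangle_D\big)+C\theta.$$

The map $g\mapsto\langle\nabla g\rangle_D$ is continuous in the uniform norm. So for every $\epsilon>0$, each $f$ has a neighbourhood $V$ with
$$\limsup_R\mathbb E\sup_{g\in V}\big(Y_Rg-G(\langle\nabla g\rangle_D)\big)\le\epsilon .$$
Adding one Poisson point changes this supremum by at most $CR^{1-d}/\omega(R)$. By the Poisson Poincaré inequality, its variance is at most $CR^{2-d}/\omega(R)^2$, which tends to $0$. A finite cover completes the proof. ∎

The next two sections prove the following.

**Proposition 5.** The limit $H=\lim_RH_R$ exists for all $a,b$, and $H_\lambda:=H(\cdot\,;1,1)$ is radial and strictly concave. If $d=2$, then $H(\cdot\,;a,b)=\sqrt{a+\lambda b}\,H_*$.

## 4. Proof of Proposition 5 for $d\ge3$

**Existence.** The quantity $M(D,K)$ is monotone and superadditive in $D$. A large dilate of a parallelepiped can be almost filled by disjoint translates of any other parallelepiped. Hence
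$$\Phi(K)=\lim_{R\to\infty}\mathbb EM(RD,K)/|RD|$$
exists and is the same for all parallelepipeds $D$. It is finite by Lemma 3, and $H(\xi)=\Phi(B-\xi)$.

The function $\Phi$ is monotone and positively homogeneous, and $\Phi(K+K')\ge\Phi(K)+\Phi(K')$. The law of $\mu$ is invariant under volume-preserving linear maps, so $\Phi(AK)=\Phi(K)$ when $|\det A|=1$. In particular $H_\lambda(\xi)=h(|\xi|)$, with $h$ concave and nonincreasing. For the rest of this section $\mu=\mu^{1,1}$.

**Step 1: $h(t)<h(0)$ for $0<t<1$.** We use optimizers for different slopes to build many independent local perturbations, and test them against a sparse additional noise.

Fix a large $L$, and partition $D_R$ into $N=(R/L)^d$ open cubes of side $L$. Let $\phi_j^\pm$ attain $M(D_R,B\mp te_j)$, and set
$$f_j^\pm=\pm tx_j+\phi_j^\pm,\qquad f_0=\frac1{2d}\sum_{j=1}^d(f_j^++f_j^-),\qquad U_j=\frac{f_j^+-f_j^-}2 .$$
All these functions are 1-Lipschitz. Also $f_0\in\operatorname{Lip}_0(D_R)$ and $R^{-d}\,\mathbb E\mu f_0\to h(t)$. The map $U=(U_1,\dots,U_d)$ equals $tx$ on $\partial D_R$. By Brouwer's theorem, $U(\overline{D_R})\supset tD_R$.

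Let $T$ be the union of the boundaries of the $N$ cubes. For $s\in(0,1)$, it is covered by $CNs^{1-d}$ balls of radius $sL$. So the points within $\ell^\infty$-distance $sL$ of $U(T)$ have volume at most $CsR^d$. Choose $s=s(t,d)$ so that this is at most $t^dR^d/2$.

The image of one cube has volume at most $(\sqrt dL)^d$. Hence at least $cN$ cubes $I$ contain a point $x_I$ with
$$|U(y)-U(x_I)|_\infty>sL\quad\text{for all }y\in T.$$
In this step, $c$ denotes positive constants depending only on $t$ and $d$. The condition is open, so $x_I$ can be chosen measurably. For these cubes put
$$\psi_I=1_I\,\big(sL-|U-U(x_I)|_\infty\big)_+\in\operatorname{Lip}_0(I).$$
This function is nonnegative and 1-Lipschitz with maximum $sL$, so $\int\psi_I\ge cL^{d+1}$.

Almost everywhere, $\nabla\psi_I$ is $0$ or one of the vectors $\pm\nabla U_j$. Therefore, for *any* signs $\sigma_I$, the gradient of
$$g=f_0+\frac1d\sum_I\sigma_I\psi_I$$
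is a convex combination of the vectors $\nabla f_j^\pm$. Thus both $g$ and $2f_0-g$ are admissible for $M(D_R,B)$. In particular,
$$\mu g\ge2\mu f_0-M(D_R,B).$$

Let $\mu'$ be an independent copy of $\mu^{\epsilon,\epsilon}$, with $\epsilon=L^{-d}$. Choose $\sigma_I$ to be the sign of $\mu'\psi_I$. With probability $e^{-1}$, the first Poisson process of $\mu'$ has no point in $I$. Integrating out the second process by Jensen's inequality, we get
$$\mathbb E\big[|\mu'\psi_I|\ \big|\ \mu\big]\ge e^{-1}\epsilon\int\psi_I\ge cL.$$
Also $\mathbb E\mu'f_0=0$, and $\mu+\mu'$ has the law of $\mu^{1+\epsilon,1+\epsilon}$. Test $\mu+\mu'$ against $g$, take expectations, and let $R\to\infty$. By (5),
$$(1+\epsilon)^\alpha h(0)\ge2h(t)-h(0)+cL\epsilon .$$
So $2(h(0)-h(t))\ge\epsilon(cL-h(0))$, which is positive for large $L$.

**Step 2: $h$ is affine on no interval.** We use volume-preserving deformations, an idea also used by Bakhtin and Dow [BD] to prove differentiability of shape functions.

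Suppose $h$ is affine on $[t-\delta,t+\delta]\subset(0,1)$. By Step 1 and concavity, $h'(t)<0$. Let $A_s=\operatorname{diag}(e^s,e^{-s},1,\dots,1)$ and $\rho_s=\sqrt{\cosh2s}$. Since $\frac12(|A_su|+|A_{-s}u|)\le\rho_s|u|$, comparing support functions gives
$$\tfrac12A_s\big(B-(t+\delta)e_1\big)+\tfrac12A_{-s}\big(B-(t-\delta)e_1\big)\subset\rho_sB-(t\cosh s+\delta\sinh s)e_1 .$$
Applying $\Phi$, for small $s$ of either sign,
$$h(t)=\tfrac12h(t+\delta)+\tfrac12h(t-\delta)\le\rho_s\,h\Big(\frac{t\cosh s+\delta\sinh s}{\rho_s}\Big)=h(t)+s\delta h'(t)+O(s^2).$$
This is impossible. So $h$ is strictly concave and strictly decreasing, and $H_\lambda$ is strictly concave. ∎

## 5. Proof of Proposition 5 for $d=2$

Equation (3) is, formally, the self-similar Legendre transform of the Monge–Ampère flow found in [AGGT]. The matching limits of [AGGT, HWWM] correspond to $\xi=0$. We need every slope, and give a separate proof by a viscosity-type comparison.

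The case $a+\lambda b=0$ is trivial. Otherwise divide $\mu$ by $\sqrt{a+\lambda b}$, so that $\operatorname{Var}(\mu g)=\int g^2$. We must show $\overline H\le H_*\le\underline H$.

**Construction of $H_*$.** The equation
$$y(r)=1-\int_0^r\Big(2\int_0^su\,y(u)^{-2}du\Big)^{1/2}ds$$
has a solution near $0$ by the contraction principle. It continues as a solution of $y^2y'y''=r$ as long as $y>0$. It is concave and strictly decreasing, so it reaches $0$ at a finite $r_0$. As $r\to0$, both $y'/r$ and $y''$ tend to $-1$. Hence
$$H_*(\xi)=\frac{y(r_0|\xi|)}{2\sqrt\pi\,r_0}$$
is continuous on $B$, is $C^2$ inside with negative definite Hessian, and solves (3).

**A coarse field.** Fix a positive definite matrix $A$ and $\delta\in(0,1)$. For large $L$, let $N=\lceil L^{\delta/(1+\delta)}\rceil$, $R=L/N$ and $\omega=\omega(R)$. As $L\to\infty$,
$$\omega(L)/\omega\to\sqrt{1+\delta},\qquad(\log N)/\omega^2\to\delta/2.$$
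Constants $C$ below do not depend on $L$ or $\delta$. Write $\langle\cdot\rangle$ for the mean over $D_L$, and $\|g\|_k=(\mathbb E\langle|g|^k\rangle)^{1/k}$.

Partition $D_L$ into $N^2$ squares $I$ of side $R$, with centres $x_I$. Let $\bar\mu=\mu(I)/R^2$ on $I$. Let $w$ be the periodic mean-zero solution of
$$-\operatorname{div}(A\nabla w)=\bar\mu-\langle\bar\mu\rangle,$$
and put $z=\nabla w/\omega$. By Parseval's identity, with $\operatorname{sinc}x=(\sin x)/x$,
$$\mathbb E\langle z\cdot Az\rangle=\frac1{\omega^2}\sum_{j\in\mathbb Z^2\setminus0}\frac{\operatorname{sinc}^2(\pi j_1/N)\operatorname{sinc}^2(\pi j_2/N)}{4\pi^2\,j\cdot Aj}=\frac{\log N+O(1)}{2\pi\omega^2\sqrt{\det A}}\to\frac{\delta}{4\pi\sqrt{\det A}}.\tag{7}$$

The periodic Green function has $L^2(D_L)$ norm at most $CL$, and its gradient is at most $C/\operatorname{dist}(x,L\mathbb Z^2)$. So $\mathbb Ew(x)^2\le CL^2$ and $\mathbb E|\nabla w(x)|^2\le C\log N$. Both $w(x)$ and $\nabla w(x)$ are linear in the independent variables $\mu(I)/R$, which have variance one and bounded fourth moments. Also $\|D^2w\|_2\le C\|\bar\mu\|_2=C/R$. Therefore, for large $L$,
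$$\sup_x\mathbb Ew(x)^4\le CL^4,\qquad\sup_x\mathbb E|z(x)|^4\le C\delta^2,\qquad\|\nabla z\|_2\le\frac C{R\omega}.\tag{8}$$
For $\phi\in\operatorname{Lip}_0(D_L)$ with $|\nabla\phi|\le2$, integration by parts gives
$$\big|\omega^{-1}\langle\bar\mu\phi\rangle-\langle Az\cdot\nabla\phi\rangle\big|\le\frac{|\mu(D_L)|}{L\omega},\tag{9}$$
and the right side has expectation $o(1)$.

**Upper bound.** Suppose $e=\max_B(\overline H-H_*)>0$. The maximum is attained at an interior point $\xi$. Let $G=H_*+e$, and choose $0<A<-D^2H_*(\xi)$.

The concave function $G(\xi+\zeta)-G(\xi)-\nabla G(\xi)\cdot\zeta$ is at most $-\frac12\zeta\cdot A\zeta$ in a small ball around $0$. By concavity it is at most $-c|\zeta|$ outside that ball. Thus, for all $v\in\mathbb R^2$ and $\zeta\in B-\xi$,
$$Av\cdot\zeta+G(\xi+\zeta)\le G(\xi)+\nabla G(\xi)\cdot\zeta+\tfrac12v\cdot Av+C|v|^4.\tag{10}$$

Let $\phi$ attain $M(D_L,B-\xi)$. Put $f=\xi\cdot x+\phi$ and $\zeta_I=\langle\nabla\phi\rangle_I$, so that $\sum_I\zeta_I=0$. Then
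$$\mu\phi=\int\bar\mu\phi+\sum_I\mu\big(1_I(f-\langle f\rangle_I)\big)-\sum_I\mu\big(1_I\,\xi\cdot(x-x_I)\big).$$
The last sum is centred. Apply Lemma 4 to the middle sum and (9) to the first term. By (8) and Poincaré's inequality, replacing $z$ by $\langle z\rangle_I$ on each square costs $O(1/\omega)$. We obtain
$$\frac{\omega(L)}\omega H_L(\xi)\le\frac1{N^2}\,\mathbb E\sum_I\big[A\langle z\rangle_I\cdot\zeta_I+G(\xi+\zeta_I)\big]+o(1).$$
By (10), Jensen's inequality, (7) and (8),
$$\sqrt{1+\delta}\;\overline H(\xi)\le\overline H(\xi)+\frac\delta{8\pi\sqrt{\det A}}+C\delta^2 .$$
Subtract $\overline H(\xi)$, divide by $\delta$, and let $\delta\to0$. Then let $A\to-D^2H_*(\xi)$. By (3) we get $\overline H(\xi)\le H_*(\xi)$, a contradiction.

**Lower bound.** Suppose $\underline H-H_*$ has a negative minimum. It is attained at an interior point $\xi$. Choose $A>-D^2H_*(\xi)$. Then for some $0<\epsilon<(1-|\xi|)/2$,
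$$\underline H(\xi+\zeta)\ge\underline H(\xi)+\nabla H_*(\xi)\cdot\zeta-\tfrac12\zeta\cdot A\zeta\qquad(|\zeta|\le\epsilon).\tag{11}$$

We first turn $w/\omega$ into an admissible function. Let $\tau=\sqrt\omega$, and let $D'\subset D_L$ be the concentric square at distance $L/\tau$ from $\partial D_L$. Take $\chi\in\operatorname{Lip}_0(D')$ with $0\le\chi\le1$ and $|\nabla\chi|\le\tau/L$, equal to $1$ at distance at least $2L/\tau$ from $\partial D_L$. By (8), $u=\chi w/\omega$ satisfies $\|\nabla u-z\|_4=o(1)$.

The Lipschitz truncation lemma [AF, DMS] gives $u_*\in\operatorname{Lip}_0(D')$ with
$$|\nabla u_*|\le\epsilon,\qquad|\{u_*\ne u\}|\le C\epsilon^{-4}\int|\nabla u|^4.$$
By Cauchy–Schwarz, $\|\nabla u_*-\nabla u\|_2\le C\|\nabla u\|_4^2\le C\delta+o(1)$. Let $\phi$ be the mollification of $u_*$ at scale $\tau R$. Mollification changes $z$ by at most $C\tau R\|\nabla z\|_2=o(1)$ in $\|\cdot\|_2$. Hence
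$$\phi\in\operatorname{Lip}_0(D_L),\quad|\nabla\phi|\le\epsilon,\quad|D^2\phi|\le\frac C{\tau R},\quad\|\nabla\phi-z\|_2\le C\delta+o(1).\tag{12}$$

Apply Lemma 2 to $\xi\cdot x+\phi$ in every square $I$, with the tangent function at $x_I$ and $\theta=C/\tau$. The slopes are $\xi_I=\xi+\nabla\phi(x_I)$. This produces a 1-Lipschitz function $\xi\cdot x+\tilde\phi$, with $|\tilde\phi-\phi|\le R$, that is affine on every $I^\theta$. Therefore
$$M(D_L,B-\xi)\ge\mu\tilde\phi+\sum_IM(I^\theta,B-\xi_I).$$

Condition on the numbers of points of each Poisson process in each square. These counts determine $\tilde\phi$ and the slopes $\xi_I$. Given the counts, the points are independent and uniform in their squares. So
$$\mathbb E\mu\tilde\phi=\mathbb E\int\bar\mu\tilde\phi=\mathbb E\int\bar\mu\phi+O(L^2).$$
For fixed $\zeta$, the conditional mean of $M(I^\theta,B-\zeta)$ is a $CR$-Lipschitz function of the counts in $I$, uniformly in $\zeta$. The counts have standard deviation $O(R)$. So replacing this conditional mean by the unconditional one costs $O(R^2)$ in expectation, also at $\zeta=\xi_I$. With Lemma 3 and (9), this gives
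$$\frac{\omega(L)}\omega H_L(\xi)\ge\mathbb E\big\langle Az\cdot\nabla\phi+\underline H(\xi+\nabla\phi)\big\rangle-o(1).$$
Insert (11), use $\langle\nabla\phi\rangle=0$, and complete the square. By (7) and (12),
$$\sqrt{1+\delta}\;\underline H(\xi)\ge\underline H(\xi)+\frac\delta{8\pi\sqrt{\det A}}-C\delta^2 .$$
As before, this gives $\underline H(\xi)\ge H_*(\xi)$, a contradiction. ∎

## 6. Proof of Theorem 1

Every $f\in S$ satisfies
$$|\nabla f|=1\quad\text{a.e. on }\{p\ne q\}.\tag{13}$$
Indeed, $f$ is also a potential for the mutually singular measures $(P-Q)_\pm$. An optimal plan between them is carried by pairs $x\ne y$ with $f(x)-f(y)=|x-y|$. If $f$ is differentiable at either point of such a pair, its gradient there has norm one.

For $f\in\mathcal L$ put $\mathcal J(f)=\int H(\nabla f;p,q)\,dx$. By (5) and (13), $\mathcal J=\mathcal H$ on $S$.

**Step 1: the effective direction.** We claim that $\mathcal J$ is upper semicontinuous, and that every continuous $G\ge\mathcal J$ on $\mathcal L$ satisfies
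$$\mathbb E\sup_{\mathcal L}(Z_n-G)_+\to0.\tag{14}$$

First suppose the intensities $p,q$ are finite linear combinations of indicators of dyadic cubes, with no singular part. For a fine dyadic grid of side $r$, put
$$\mathcal J_r(f)=\sum_I|I|\,H\big(\langle\nabla f\rangle_I;\,p|_I,\,q|_I\big).$$
These functionals are continuous. They decrease to $\mathcal J$ as $r\to0$, by Jensen's inequality and Lebesgue differentiation. So $\mathcal J$ is upper semicontinuous. By compactness, for any $\epsilon>0$ we have $\mathcal J_r\le G+\epsilon$ when $r$ is small.

The terms $\langle f\rangle_IZ_n(I)$ vanish uniformly in $f$, in $L^1$, because $\sqrt n\,t_n\to\infty$. Lemma 4, applied in each cube with $R=rn^{1/d}$, then gives $\mathbb E\sup(Z_n-\mathcal J_r)_+\to0$. This proves (14) in this case.

In general, Lemma 1(b) lets us discard the singular part of $Q$ from $Z_n$. Approximate $p$, and $q$ if $\lambda>0$, by step functions in the sense of $\Lambda$. By Lemma 1(b) and (5), this changes $Z_n$ (asymptotically, in expected norm) and $\mathcal J$ (uniformly) by arbitrarily little. Both claims follow. In particular $S^*$ is nonempty and compact, and it is convex because $\mathcal H$ is concave.

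**Step 2: the directional derivative.** For compact $K\subset\mathcal L$ put
$$\Delta_n(K)=t_n^{-1}\big(\max_K(F+\nu_n)-W\big).$$
By (4) and (14), for every continuous $G\ge\mathcal J$,
$$\Delta_n(K)\le t_n^{-1}\big(\max_K(F+t_nG)-W\big)+o_{L^1}(1).$$
By (2), the first term tends to $\max_{K\cap S}G$ if $K$ meets $S$. Otherwise it tends to $-\infty$. Choose continuous functions $G$ decreasing to $\mathcal J$. Their maxima on $K\cap S$ decrease to that of $\mathcal J$. So, when $K$ meets $S$,
$$\mathbb E\Big(\Delta_n(K)-\max_{K\cap S}\mathcal H\Big)_+\to0.\tag{15}$$

**Step 3: the lower bound.** Fix $f\in S$ and a small $\theta>0$. Take the grid with a vertex at $0$ and side
$$r=Ln^{-1/d}\ \ (d\ge3),\qquad r=n^{-\delta}\ \ (d=2),$$
where $L$ is large and $\delta$ is small. For an open grid cube $I$, put
$$\Gamma_n(I)=\mathbb E\sup\big\{t_n^{-1}F(g-f)+Z_n(g-f):\ \operatorname{Lip}g\le1,\ g=f\text{ outside }I\big\}\ge0.$$
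Modifications in different cubes can be made simultaneously, and $\mathbb EZ_nf=0$. By (4),
$$\mathbb E\Delta_n(\mathcal L)\ge\sum_I\Gamma_n(I)-o(1).$$

Consider a point $x$ at which $p(x)=q(x)=a>0$ and $f$ has gradient $\xi$ with $|\xi|<1$. Let $I$ be the cube containing $x$. For almost every such $x$,
$$|P-a\,dy|(I)+|Q-a\,dy|(I)=o(r^d).$$
For large $n$, Lemma 2 applies with the tangent function at $x$ and gives a deterministic $\tilde f$. Use the competitors $g=\tilde f+\phi$, with $\phi\in\operatorname{Lip}_0(I^\theta)$ and $\nabla\phi\in B-\xi$. They satisfy $|g-f|\le r$, and $\mathbb EZ_n(\tilde f-f)=0$. By Lemma 1(a), replacing $P$ and $Q$ by $a\,dy$ in $Z_n$ costs $o(r^d)$. With $R=(1-2\theta)rn^{1/d}$, we obtain
$$\frac{\Gamma_n(I)}{r^d}\ge(1-2\theta)^d\frac{\omega(R)}{\omega(n^{1/d})}H_R(\xi;a,a)-\frac r{t_n}\,\frac{|P-Q|(I)}{r^d}-o(1).$$

The middle term tends to $0$. For $d\ge3$ this is because $r/t_n=L$, and for $d=2$ it follows from (B). The first term equals $(1-2\theta)^dH_{(1-2\theta)L}(\xi;a,a)$ if $d\ge3$. It tends to $(1-2\theta)^2\sqrt{1-2\delta}\,H(\xi;a,a)$ if $d=2$.

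Integrate in $x$ and apply Fatou's lemma, first as $n\to\infty$ and then as $L\to\infty$ or $\delta\to0$. Finally let $\theta\to0$. By (13), the points not considered contribute nothing to $\mathcal H(f)$. Hence
$$\liminf_n\mathbb E\Delta_n(\mathcal L)\ge\mathcal H(f).$$

Together with (15), this gives $\Delta_n(\mathcal L)\to\max_S\mathcal H$ in $L^1$. Now apply Step 2 to $K=\{f:\operatorname{dist}(f,S^*)\ge\epsilon\}$. With probability tending to one, $\Delta_n(K)<\Delta_n(\mathcal L)$, and then $K$ contains no empirical potential. ∎

## 7. Proof of Theorem 2

**Structure of $S^*$.** Let $\Omega_1,\dots,\Omega_k$ be the components of $\Omega$, and let $\pi$ be an optimal plan from $P$ to $Q$. Put
$$\Sigma_i=\overline{\Omega_i}\cup\operatorname{supp}\pi(\overline{\Omega_i}\times\cdot),\qquad\Sigma=\bigcup_i\Sigma_i=\operatorname{supp}P\cup\operatorname{supp}Q.$$
Let $f,g\in S^*$ and $u=g-f$. Since $S$ is convex and $H_\lambda$ is strictly concave, $\nabla u=0$ a.e. on $\Omega$. By optimality, $u(x)=u(y)$ for $\pi$-a.e. $(x,y)$. So $u$ is constant on each $\Sigma_i$.

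Fix $f^*\in S^*$. Restricted to $\Sigma$ and taken modulo constants, $S^*-f^*$ is a compact convex set $K$ spanning a space $E$ of dimension at most $k-1$.

Put $\mathbb G_n=\sqrt n\,\nu_n$ and $T_n=\max_{S^*}\nu_n$. By the finite-dimensional central limit theorem, $\sqrt n\,T_n\Rightarrow\max_{S^*}\mathbb G$, with convergence of second moments. So it suffices to prove
$$n\operatorname{Var}(W_n-T_n)\to0.\tag{16}$$

**Resampling.** Let $f_n$ and $g_n$ attain $W_n$ and $T_n$. Replace the first observation $X$ from $P$ by an independent copy $X'$, and mark the resulting objects with primes. By optimality,
$$f_n'(X)-f_n'(X')\le n(W_n-W_n')\le f_n(X)-f_n(X').$$
The same inequalities hold for $T_n$, with $g_n'$ and $g_n$. We prove the following below.

**Claim.** Modulo constants, the differences between $f_n,f_n',g_n,g_n'$ tend to $0$ in probability, uniformly on bounded subsets of $\Sigma$.

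Given the claim, $n[(W_n-T_n)-(W_n'-T_n')]\to0$ in probability. This quantity is bounded by $2|X-X'|$, so it also tends to $0$ in $L^2$. The same argument applies to an observation from $Q$, with $m$ in place of $n$. The Efron–Stein inequality gives $\operatorname{Var}(W_n-T_n)=o(1/n+1/m)$, which is (16).

**Proof of the claim in case 1.** Here $E=\{0\}$, so the claim follows from $\operatorname{dist}(f_n,S^*)\to0$.

**Proof of the claim in case 2.** Now $\Sigma$ is compact. By Theorem 1 there are $\bar f_n\in S^*$ with $\epsilon_n=\sup_\Sigma|f_n-\bar f_n|\to0$ in probability. We show that $\bar f_n$ nearly maximizes $\mathbb G_n$ on $S^*$.

Let $v_1<\dots<v_l$, with $l\le k$, be the values of $u=g_n-\bar f_n$ on $\Sigma$. Shorten each gap between these values by setting, on $\Sigma$,
$$\tilde u=\sum_{j<l}(v_{j+1}-v_j-2\epsilon_n)_+\,1\{u>v_j\}.$$
We check that $(f_n+\tilde u)(x)-(f_n+\tilde u)(y)\le|x-y|$ on $\Sigma$. This is clear if $\tilde u(x)\le\tilde u(y)$. Otherwise $\tilde u(x)-\tilde u(y)\le u(x)-u(y)-2\epsilon_n$, so the left side is at most $g_n(x)-g_n(y)\le|x-y|$.

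Thus $f_n+\tilde u$ extends to a 1-Lipschitz function. Also $(P-Q)\tilde u=0$, since $\tilde u(x)=\tilde u(y)$ for $\pi$-a.e. $(x,y)$. The optimality of $f_n$ therefore gives $\nu_n\tilde u\le0$. Consequently
$$\max_{S^*}\mathbb G_n-\mathbb G_n\bar f_n\le\mathbb G_n(u-\tilde u)\le2k\epsilon_n\max_{J\subset\{1,\dots,k\}}\Big|\mathbb G_n\Big(\bigcup_{i\in J}\Sigma_i\Big)\Big|=o_{\mathbb P}(1).$$
Since $\|\mathbb G_n-\mathbb G_n'\|=O(n^{-1/2})$, all of $\bar f_n,\bar f_n',g_n,g_n'$ maximize $\mathbb G_n$ on $S^*$ up to $o_{\mathbb P}(1)$.

For $z$ in the dual space $E^*$, let $d_\epsilon(z)$ be the diameter of $\{u\in K:z(u)\ge\max_Kz-\epsilon\}$. This function is upper semicontinuous in $z$. It decreases to $0$ as $\epsilon\downarrow0$ at every point where the support function of $K$ is differentiable, hence almost everywhere.

The Gaussian vector $\mathbb G|_E$ is nondegenerate, because $\operatorname{Var}_Pu>0$ for nonzero $u\in E$. By the portmanteau theorem, for every $\eta>0$,
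$$\lim_{\epsilon\downarrow0}\limsup_n\mathbb P\big(d_\epsilon(\mathbb G_n|_E)\ge\eta\big)=0 .$$
This proves the claim.

**Positivity of $\sigma^2$.** If $P=Q$, then $0\in S^*$, so $\sigma^2=0$. If $P\ne Q$, then $\{p>q\}$ has positive measure. By (13), $f^*$ is then not $P$-a.s. constant. ∎

## 8. Proof of Theorem 3

We keep $P-Q$, and hence $S$, fixed. We vary the mass common to $P$ and $Q$, which changes the selected potential.

Let $V=[0,2]\times[0,1]^{d-1}$, with faces $V_i=V\cap\{x_1=2i\}$ for $i=0,1$. Let $\gamma_-$ and $\gamma_+$ be the uniform laws on $V\cap\{x_1\le1\}$ and $V\cap\{x_1\ge1\}$. Let $\gamma$ be uniform on a ball $Y$ at distance more than $2$ from $V$. Let $D$ be a closed ball whose interior contains $Y$ and $V+2B$. For a probability measure $\rho$ on $D$, put
$$P=\tfrac{1-\epsilon}2(\gamma_++\gamma)+\epsilon\rho,\qquad Q=\tfrac{1-\epsilon}2(\gamma_-+\gamma)+\epsilon\rho .$$
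For every $\rho$, we have $S=\{f\in\mathcal L:f=x_1\text{ on }V\}$.

The open set $U_i=\{x\in\operatorname{int}D:\operatorname{dist}(x,V_{1-i})>2\}$ is connected, contains $Y$, and has $V_i$ in its closure. The functions $(2-\operatorname{dist}(\cdot,V_1))_+$ and $\min(2,\operatorname{dist}(\cdot,V_0))$ belong to $S$. They are constant on $U_0$ and $U_1$, respectively.

Any probability measure on $D$ is the weak limit of positive densities $\rho_k$ with $\int\rho_k^\alpha\to0$. To obtain them, approximate it by finitely many atoms, spread these over tiny balls, and add a tiny uniform part.

Fix $i$ and a small $s>0$, and take $\rho=(1-s)\rho_k+s\operatorname{Unif}(U_i)$. Then Theorem 2(1) applies. Condition (B) holds because $P-Q$ has a piecewise constant density.

As $k\to\infty$, the functional $\mathcal H$ converges uniformly on $S$ to $\int_{U_i}H_0(\nabla f)\,p_\infty^\alpha$, for some $p_\infty>0$ on $U_i$. The maximizers of this limit are exactly the potentials that are constant on $U_i$, and that constant must be $2i$. By compactness and upper semicontinuity, the selected potentials tend to $2i$ uniformly on $Y$. So for large $k$ the limiting variance lies in
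$$J_i=[\sigma_i^2-C\epsilon,\ \sigma_i^2+C\epsilon],\qquad\sigma_i^2=\tfrac1{24}+\tfrac14\big(2i-\tfrac32\big)^2,$$
where $C$ depends only on $D$. Fix $\epsilon$ so that $J_0$ and $J_1$ are disjoint subsets of $(0,\infty)$.

Choose weakly open neighbourhoods $\mathcal U_i$ of $\{N(0,v):v\in J_i\}$ with disjoint closures. For fixed $n$, the law of (1) depends continuously on $\rho$. By the above, each set
$$\{\rho:\text{ the law of (1) lies in }\mathcal U_i\text{ for some }n\ge N\}$$
is therefore open and dense in the compact space of probability measures on $D$. The measures with full support form a dense $G_\delta$ set. By Baire's theorem, some $\rho$ lies in all these sets. For this $\rho$, the law of (1) visits both $\mathcal U_0$ and $\mathcal U_1$ infinitely often, so it does not converge. ∎
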